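\documentclass{amsart}

\usepackage{amssymb,mathrsfs}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Hfin}{\cH^{\mathrm{fin}}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\id}{\mathrm{id}}
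\newcommand{\rel}{\mathrm{rel}}
\newcommand{\longto}{\longrightarrow}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\title[Lichtenbaum--Quillen for the chromatic tower]
  {The Lichtenbaum--Quillen property for Waldhausen's chromatic tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

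\begin{document}

\begin{abstract}
  We prove the chromatic Lichtenbaum--Quillen property for the
  $E(n)$-local sphere spectrum: for all $n$ and all primes $p>n+1$, the
  map $K(L_nS)_{(p)} \to L_{n+1}^f K(L_nS)$ is an isomorphism on homotopy
  in high degrees.  The same holds for the $n$-th layer of Waldhausen's
  chromatic tower whenever $p-1$ does not divide~$n$, and for the
  $K(2)$-local sphere when $p\ge5$.  The proof expresses the layers in
  terms of topological cyclic homology, and then compares $\bT$- and
  $C_p$-Tate constructions with coefficients in a finite spectrum.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fix a prime~$p$.  We show that the algebraic $K$-theory of the
$E(n)$-local sphere agrees in high degrees with its height~$n+1$ finite
localization, provided that $p>n+1$.  For $n=0$ this is the
Lichtenbaum--Quillen conjecture for the rational numbers.

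\subsection{Context}
Lun{\o}e--Nielsen and Rognes~\cite{LNR26} study $TP(MU)$ as a step
towards $K(S)$, and towards $K$-theoretic phenomena of all chromatic
heights.  An older route to the same goal, proposed by
Waldhausen~\cite{Wal84}, is the chromatic tower
\[
  K(S_{(p)}) \longto \dots \longto K(L_nS) \longto K(L_{n-1}S)
  \longto \dots \longto K(\bQ) \,.
\]
Its $n$-th layer is the $K$-theory of the category $\Sp_{K(n)}^\omega$ of
compact $K(n)$-local spectra.

Let us say that a spectrum~$X$ has the \emph{Lichtenbaum--Quillen
property of height~$n+1$} if the fiber of $X_{(p)} \to L_{n+1}^f X$ is
bounded above.  For each finite spectrum~$V$ of type~$n+1$, the
localization homomorphism
\[
  V_*(X) \longto v_{n+1}^{-1} V_*(X)
\]
is then an isomorphism in high degrees.  Ausoni and
Rognes~\cite{AR02},~\cite{AR08} conjectured such behavior for the
$K$-theory of suitably finite ring spectra of height~$n$, including the
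$K(n)$-local sphere and its finite Galois extensions.

At the bottom of the tower the property is a consequence of the
Voevodsky--Rost theorem~\cite{Voe11}.  It was proved for $BP\langle
1\rangle$ at $p\ge5$ in~\cite{AR02}, and for $BP\langle n\rangle$ in
general by Hahn--Wilson~\cite{HW22}.  For the tower itself, the results
known to us concern height one.  Levy~\cite{Lev22} expressed
$K(L_{K(1)}S)$ through the topological cyclic homology of a
$(-1)$-connective ring spectrum~$j_\zeta$, and Lee--Levy~\cite{LL23}
proved the Segal conjecture for $THH(j_\zeta)$ at odd primes.
Burklund--Hahn--Levy--Schlank~\cite{BHLS} established
Lichtenbaum--Quillen theorems for such homotopy fixed points of
$\bZ$-actions, in the course of disproving the telescope conjecture.  At
height~$n$, the group~$\bZ$ gets replaced by the Morava stabilizer
group, which has dimension~$n^2$.

\subsection{Main theorem}
Let $E_n$ be the Lubin--Tate spectrum of the Honda formal group over
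$\bF_{p^n}$, with its action by the extended stabilizer group $\bG_n =
\bS_n \rtimes \mathrm{Gal}(\bF_{p^n}/\bF_p)$.  The following is proved
in Subsection~\ref{sec:finale}.

\begin{theorem} \label{thm:main}
  Let $n\ge1$.  Each of the following spectra has the
  Lichtenbaum--Quillen property of height~$n+1$.
  \begin{enumerate}
  \item $K(L_nS)$, if $p>n+1$.
  \item $K(\Sp_{K(n)}^\omega)$, if $p-1$ does not divide~$n$.
  \item The $K$-theory of compact $K(n)$-local $E_n^{hU}$-modules, for
    any prime~$p$ and any open subgroup $U \subset \bG_n$ such that
    $U \cap \bS_n$ has no element of order~$p$.
  \item $K(L_{K(2)}S)$, if $n=2$ and $p\ge5$.
  \end{enumerate}
\end{theorem}

\begin{remark}
  The height is optimal.  By~\cite{CMNN24}, each of these spectra is
  $T(n+1)$-equivalent to a ring spectrum mapping to $K(E_n)$, and the
  latter is not $T(n+1)$-acyclic by~\cite{Yua26}.

  Two cases remain open.  We do not treat $K(\Sp_{K(n)}^\omega)$ when
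  $p-1$ divides~$n$, since $\bS_n$ then has infinite cohomological
  dimension.  For $n\ge3$ not divisible by $p-1$, part~(2) reduces the
  question for the ring spectrum $L_{K(n)}S$ to the one for
  $L_{n-1}L_{K(n)}S$, which we do not settle.  We also make no claim of
  finite generation, which already fails at height one~\cite{BHLS}.
\end{remark}

\subsection{A connective model}
In Section~\ref{sec:model} we take connective covers in the descent
diagram for $L_{K(n)}S \to E_n$.  This gives a stable category~$\cC$
having $\Sp_{K(n)}^\omega$ as a quotient, together with a reduction
functor to the bounded derived category~$\cD$ of finite Morava modules.
The construction is a variant of Pstr\k{a}gowski's synthetic
spectra~\cite{Pst23}, and we use it as Blumberg--Mandell~\cite{BM08} use
$ku$ to study $K(KU)$.

In Section~\ref{sec:trace} we show that the relative $K$-theory of
$\cC \to \cD$ agrees with the relative topological cyclic homology
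$TC^{\rel}(\cC)$.  The device employed there, a finite resolution by
module categories over connective ring spectra, is due to
Levy--Sosnilo~\cite{LS25}.  We include proofs of what we need, but the
next result should be regarded as an application of their method.  For
$n=1$ it is a form of Levy's theorem.

\begin{theorem} \label{thm:layer}
  If $p-1$ does not divide~$n$, there is a cofiber sequence
  \[
    TC^{\rel}(\cC) \longto K(\Sp_{K(n)}^\omega)
    \longto K(\bF_p) \vee \Sigma K(\bF_p)
  \]
  whose first term is $(2p-1-n^2-n)$-connective.  In particular,
  $K_0(\Sp_{K(n)}^\omega) \cong \bZ$ if also $2p-2 \ge n^2+n$.
\end{theorem}

\subsection{Outline of proof}
The main work is to show that $W \wedge TC(\cC)$ and $W \wedge TC(\cD)$
are bounded above for \emph{some} nonzero finite spectrum~$W$.  As
in~\cite{HW22}, we prove that the cyclotomic structure map~$\varphi$ is
an isomorphism in high degrees, while the canonical map is zero there.
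We do this without calculating any topological Hochschild homology
groups beyond those of~$\bF_p$.

For $Y = THH(MU)$, it is shown in~\cite{LNR26} that the restriction map
from $(H\bF_p \wedge Y)^{t\bT}$ to $(H\bF_p \wedge Y)^{tC_p}$ is
injective on homotopy.  In Section~\ref{sec:tate} we prove a counterpart
in which $H\bF_p$ is replaced by a finite spectrum.  It holds whenever
the $C_p$-Tate spectral sequence for~$Y$ has a strong form of horizontal
vanishing line.  This reduces the problem to two statements about the
group~$C_p$.

Both statements make sense for $THH$ with coefficients in a bimodule.  In
Section~\ref{sec:bimodules} we show that they are preserved by cofiber
sequences of bimodules, and by cyclic permutation of tensor factors.  In
Section~\ref{sec:lq} these two operations reduce them, for~$\cC$
and~$\cD$, to B{\"o}kstedt periodicity.  Finally, the upper bound on
redshift from~\cite{CMNN24} lowers the type of~$W$ to~$n+2$.

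\subsection{Conventions}
Categories are $\infty$-categories, $\map$ denotes the mapping spectrum,
and $K$ denotes nonconnective $K$-theory.  Quotients of small stable
categories are idempotent completed.  Group actions are Borel actions,
and $\bT$ is the circle group.  Finite spectra are $p$-local, and carry
the trivial action.  An object is \emph{bounded} if it is bounded both
above and below.

\section{The $\bT$-Tate construction with finite coefficients}
\label{sec:tate}

\subsection{Tate bounded spectra}

\begin{definition}
  A spectrum~$Z$ with $C_p$-action is \emph{Tate bounded} if there is a
  constant $c\ge1$ such that
  \[
    (\tau_{\ge m+c} Z)^{tC_p} \longto (\tau_{\ge m} Z)^{tC_p}
  \]
  is null-homotopic for each $m\ge0$.
\end{definition}

\begin{lemma} \label{lem:thick}
  The Tate bounded spectra form a thick subcategory, which contains all
  induced spectra $C_{p+} \wedge Z$.
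\end{lemma}

\begin{proof}
  Truncations of induced spectra are induced, and so have trivial Tate
  construction.  Closure under retracts and desuspension is clear, and
  suspension increases~$c$ by at most one.

  Let $Z' \to Z \to Z''$ be a cofiber sequence, where $Z'$ and~$Z''$ are
  Tate bounded with constants $c'$ and~$c''$.  Let $G_m$ be the fiber of
  $\tau_{\ge m} Z \to \tau_{\ge m} Z''$.  It is $(m-1)$-connective, and
  $\tau_{\ge m} G_m \simeq \tau_{\ge m} Z'$.  Hence $G_{m+c'+1} \to G_m$
  factors through $\tau_{\ge m+c'} Z' \to \tau_{\ge m} Z'$, and is null
  on Tate constructions.  The map
  $(\tau_{\ge m+c'+c''+1} Z)^{tC_p} \to (\tau_{\ge m+c'+1} Z)^{tC_p}$
  lifts to $G_{m+c'+1}^{tC_p}$ by the hypothesis on~$Z''$.  Thus $Z$ is
  Tate bounded with constant $c'+c''+1$.
\end{proof}

\subsection{Restriction from $\bT$ to $C_p$}

Let $\lambda$ be the complex line on which $z \in \bT$ acts by~$z^p$,
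and let $a \colon S^{-\lambda} \to S^0$ be its Euler class.  The cofiber
of~$a$ is the dual of $\bT/C_{p+}$.  For each spectrum~$Z$ with
$\bT$-action we therefore have natural cofiber sequences
\begin{equation} \label{eq:euler}
  (S^{-(j+1)\lambda} \wedge Z)^{t\bT} \overset{a}\longto
  (S^{-j\lambda} \wedge Z)^{t\bT} \overset{F}\longto
  \Sigma^{-2j} Z^{tC_p} \,,
\end{equation}
where $F$ is the restriction map.

The first half of the following proof is an argument of
Mahowald--Rezk~\cite{MR99}.

\begin{lemma} \label{lem:mitchell}
  For each $b\ge0$ there is a nonzero finite spectrum~$W$, annihilated
  by a power of~$p$, such that $a \wedge W \wedge Z$ is equivariantly
  null for every $p$-local spectrum~$Z$ with $\bT$-action whose homotopy
  is concentrated in degrees $[0,b]$.
\end{lemma}

\begin{proof}
  Let $R = \tau_{\le b} S_{(p)}$.  The Steenrod algebra~$\sA$ is
  coherent, and $R$ is built from finitely many suspensions of
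  $H\bZ_{(p)}$ and~$H\bF_p$.  Hence its mod~$p$ cohomology is finitely
  presented, so that $H^*(R) \cong \sA \otimes_{\sA(h)} N$ for some
  $h\ge0$ and some $\sA(h)$-module~$N$.  By Mitchell~\cite{Mit85} there
  is a nonzero finite spectrum~$W$ with $H^*(W)$ free over~$\sA(h)$.  It
  is rationally trivial, and
  \[
    H^*(W \wedge R) \cong \sA \otimes_{\sA(h)} (H^*(W) \otimes N)
  \]
  is free over~$\sA$.  Thus $W \wedge R$ is a wedge of suspensions
  of~$H\bF_p$.

  The mod~$p$ Euler class of~$\lambda$ vanishes, so $a \wedge H\bF_p$
  and $a \wedge W \wedge R$ are equivariantly null.  The lemma follows,
  since $Z$ is an equivariant retract of $R \wedge Z$.
\end{proof}

\begin{proposition} \label{prop:injective}
  Let $Y$ be a connective $p$-local spectrum with $\bT$-action, which is
  Tate bounded as a spectrum with $C_p$-action.  There is a nonzero
  finite spectrum~$W$, annihilated by a power of~$p$, such that
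  \[
    F_* \colon \pi_*(W \wedge Y)^{t\bT} \longto \pi_*(W \wedge Y)^{tC_p}
  \]
  is injective.
\end{proposition}

\begin{proof}
  Let $c$ be a constant for~$Y$, and choose $W$ as in
  Lemma~\ref{lem:mitchell} with $b=2c$.  Write
  \[
    M(Z) = \bigoplus_{j \in \bZ}
    \pi_* (S^{-j\lambda} \wedge W \wedge Z)^{t\bT} \,.
  \]
  By~\eqref{eq:euler}, the kernel of~$F_*$ on $M(Z)$ is $aM(Z)$.  We
  must show that $aM(Y) = 0$.

  Since $W$ is finite, smashing with it commutes with $(-)^{tC_p}$.  For
  $m\ge0$, the image of $M(\tau_{\ge m+c} Y) \to M(\tau_{\ge m} Y)$
  therefore lies in $\ker(F_*) = aM(\tau_{\ge m} Y)$.  Using this for
  $m=c$ and $m=0$, we see that $M(\tau_{\ge 2c} Y)$ maps into $a^2M(Y)$.
  On the other hand, $a$ acts trivially on $M(\tau_{<2c} Y)$, so every
  element of $aM(Y)$ comes from $M(\tau_{\ge 2c} Y)$.  Hence
  \[
    aM(Y) = a^2 M(Y) \,.
  \]
  It follows that each homogeneous $x_0 \in aM(Y)$ extends to a sequence
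  of homogeneous classes $x_i \in aM(Y)$ with $x_i = a x_{i+1}$.

  It remains to prove that $\holim_j (S^{-j\lambda} \wedge Z)^{t\bT}$ is
  trivial for $Z = W \wedge Y$.  By~\cite[Lem.~II.4.2]{NS18}, the map
  $X^{t\bT} \to (X^{tC_p})^{h\bT/C_p}$ is a $p$-completion for each
  bounded below~$X$.  As $Z$ is annihilated by a power of~$p$, we get
  \[
    \holim_j \, (S^{-j\lambda} \wedge Z)^{t\bT}
    \simeq \holim_j \, (S^{-j\lambda} \wedge Z^{tC_p})^{h\bT/C_p}
    \simeq \map(S^{\infty\lambda}, Z^{tC_p})^{h\bT/C_p} \,.
  \]
  This is trivial because $S^{\infty\lambda}$ is contractible.
\end{proof}

\subsection{A boundedness criterion}

\begin{definition}
  A spectrum~$X$ is \emph{virtually bounded above} if $W \wedge X$ is
  bounded above for some nonzero finite spectrum~$W$.
\end{definition}

A smash product of nonzero finite spectra is nonzero, so these spectra
form a thick subcategory.

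\begin{theorem} \label{thm:criterion}
  Let $Y$ be a bounded below $p$-local cyclotomic spectrum.  Suppose that
  $Y$ is Tate bounded, and that the fiber of
  $\varphi \colon Y \to Y^{tC_p}$ is bounded above.  Then $TC(Y)$ is
  virtually bounded above.
\end{theorem}

\begin{proof}
  After suspending we may assume that $Y$ is connective.  Choose $W$ as
  in Proposition~\ref{prop:injective}.  By~\cite[Cor.~1.5]{NS18},
  $W \wedge TC(Y)$ is the fiber of
  \[
    \varphi^{h\bT} - \can \colon
    (W \wedge Y)^{h\bT} \longto (W \wedge Y)^{t\bT} \,.
  \]
  Homotopy fixed points preserve bounded above spectra, so
  $\varphi^{h\bT}$ is an isomorphism on homotopy in high degrees.  For
  the same reason, each class $x \in \pi_* (W \wedge Y)^{h\bT}$ of high
  degree lifts to $(W \wedge \tau_{\ge c} Y)^{h\bT}$, where $c$ is a
  constant for~$Y$.  Then $F_* \can_*(x) = 0$, and so $\can_*(x) = 0$.
  Thus $\varphi^{h\bT} - \can$ is an isomorphism in high degrees.
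\end{proof}

\section{The cyclotomic structure map with coefficients}
\label{sec:bimodules}

\subsection{Tame functors}

Let $\cX$ be a compactly generated stable category.  All functors in this
section preserve colimits.  An endofunctor~$\Phi$ of~$\cX$ is the same
thing as a bimodule over the spectral category~$\cX^\omega$ of compact
objects.  We write $THH(\Phi)$ for the topological Hochschild homology of
$\cX^\omega$ with coefficients in that bimodule.

We use the following standard properties of the cyclic bar construction;
see~\cite{LM12}, \cite[\S III.2]{NS18} and~\cite{KMN23}.
\begin{enumerate}
\item[(a)] Rotation gives a $C_p$-action on $THH(\Phi^p)$, where $\Phi^p$
  is the $p$-fold composite.  The Tate diagonal, applied in each
  simplicial degree, gives a natural map
  \[
    \varphi_\Phi \colon THH(\Phi) \longto THH(\Phi^p)^{tC_p} \,.
  \]
  For $\Phi = \id$ this is the cyclotomic structure map of
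  $THH(\cX^\omega)$.
\item[(b)] For functors $\Psi \colon \cX \to \cY$ and
  $\Psi' \colon \cY \to \cX$ there is an equivalence
  $THH(\Psi'\Psi) \simeq THH(\Psi\Psi')$ and a $C_p$-equivariant
  equivalence $THH((\Psi'\Psi)^p) \simeq THH((\Psi\Psi')^p)$, and these
  commute with~$\varphi$.  In each case the two sides are the two
  iterated realizations of one bisimplicial spectrum, and $\varphi$ is
  defined in each bidegree.
\item[(c)] For a pointed space~$A$ we have
  $THH((A \wedge \Phi)^p) \simeq A^{\wedge p} \wedge THH(\Phi^p)$.  The
  map $\varphi_{A \wedge \Phi}$ is obtained from $A \wedge \varphi_\Phi$
  by moving $A$ inside the Tate construction and applying the diagonal
  $A \to A^{\wedge p}$.
\end{enumerate}

\begin{definition}
  An endofunctor~$\Phi$ is \emph{tame} if $THH(\Phi^p)$ is Tate bounded
  and the fiber of~$\varphi_\Phi$ is bounded above.
\end{definition}

\begin{lemma} \label{lem:tame}
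  The tame endofunctors of~$\cX$ form a thick subcategory.  A composite
  $\Psi'\Psi$ is tame if and only if $\Psi\Psi'$ is tame.
\end{lemma}

\begin{proof}
  We argue as for the exactness of the topological Singer construction,
  cf.~\cite{LNR12} and~\cite[\S III.1]{NS18}.  A cofiber sequence
  $\Phi' \to \Phi \to \Phi''$ gives a finite equivariant filtration of
  $THH(\Phi^p)$.  Its $j$-th layer is the sum of the spectra
  $THH(\Phi_1 \cdots \Phi_p)$ in which $j$ of the factors equal~$\Phi''$
  and the others equal~$\Phi'$.  For $0<j<p$ the group~$C_p$ permutes
  these summands freely, so that the layer is induced.

  It follows that $\Phi \mapsto THH(\Phi^p)^{tC_p}$ is exact.  By
  Lemma~\ref{lem:thick}, it also follows that if two of
  $THH((\Phi')^p)$, $THH(\Phi^p)$ and $THH((\Phi'')^p)$ are Tate bounded,
  then so is the third.  Closure under retracts is clear, and the last
  claim is a consequence of~(b).
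\end{proof}

\begin{corollary} \label{cor:tame-tc}
  Suppose that $THH(\cX^\omega)$ is bounded below.  Let $A$ be a finite
  pointed complex whose reduced integral homology is a nonzero
  $p$-group.  If $A \wedge \id_{\cX}$ is tame, then $TC(\cX^\omega)$ is
  virtually bounded above.
\end{corollary}

\begin{proof}
  The cofiber of $A \to A^{\wedge p}$ is built from finitely many free
  $C_p$-cells.  By~(c) and Lemma~\ref{lem:thick}, the hypotheses of
  Theorem~\ref{thm:criterion} hold for $Y = A \wedge THH(\cX^\omega)$.
\end{proof}

\subsection{Bimodules over polynomial algebras}

\begin{proposition} \label{prop:polynomial}
  Let $P$ be a polynomial algebra on finitely many generators over a
  finite field of characteristic~$p$.  Each endofunctor~$\Phi$ of
  $\Mod(P)$ such that $\Phi(P)$ is bounded is tame.
\end{proposition}

\begin{proof}
  By Lemma~\ref{lem:tame} and induction over the Postnikov tower, we may
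  assume that the bimodule $\Phi(P)$ is discrete.  It is then a module
  over the ordinary ring $P \otimes_{\bF_p} P$.

  First let $P = \bF_p$, so that $\Phi = I_+ \wedge \id$ for a set~$I$.
  Let $T = THH(\bF_p)$.  We recall from~\cite[\S IV.4]{NS18} that
  $\pi_* T = \bF_p[\mu]$ with $|\mu|=2$, and that
  $\varphi \colon T \to T^{tC_p}$ is a connective cover.  Moreover, $\mu$
  lifts to a class in $\pi_2 T^{h\bT}$ whose canonical image in
  $\pi_2 T^{tC_p}$ is zero.

  By~(c), $THH(\Phi^p)$ is the sum of $Z = I_+ \wedge T$ and an induced
  spectrum.  For $m\ge0$, the map $\tau_{\ge m+2} Z \to \tau_{\ge m} Z$
  is equivalent to multiplication by the lift of~$\mu$ on the equivariant
  $T$-module $\tau_{\ge m} Z$.  It is therefore null on Tate
  constructions, and $Z$ is Tate bounded.

  Consider the assembly map
  $\alpha \colon I_+ \wedge T^{tC_p} \to Z^{tC_p}$.  Its reduction
  modulo~$\mu$ is the assembly map for $T/\mu = H\bF_p$, which is an
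  equivalence since Tate cohomology commutes with sums.  Hence $\mu$ acts
  both invertibly and trivially on the $T^{tC_p}$-module given by the
  cofiber of~$\alpha$, and $\alpha$ is an equivalence.  The fiber of
  $\varphi_\Phi$ is then a sum of copies of the fiber of~$\varphi$, and
  is bounded above.

  For general~$P$, the ring $P \otimes_{\bF_p} P$ has finite global
  dimension, so by Lemma~\ref{lem:tame} we may assume that $\Phi(P)$ is
  free over it, on a set~$I$.  Then $\Phi = \Psi'\Psi$, where
  $\Psi \colon \Mod(P) \to \Mod(\bF_p)$ is the forgetful functor and
  $\Psi'(Y) = I_+ \wedge P \otimes_{\bF_p} Y$.  Since $\Psi\Psi'(\bF_p)$
  is discrete, $\Psi\Psi'$ is tame by the first case.  Hence so
  is~$\Phi$.
\end{proof}

\section{A connective model for the $K(n)$-local category}
\label{sec:model}

\subsection{Admissible extensions}

Let $n\ge1$ and $k = \bF_{p^n}$.  Let $\Delta$ be a subgroup of the
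central subgroup $\mu_{p-1} \subset \bS_n$, and set $E = E_n^{h\Delta}$.
Then
\[
  E_* = E_0[w^{\pm1}] \,, \qquad
  E_0 = \bW(k)[[u_1, \dots, u_{n-1}]] \,, \qquad
  |w| = q := 2|\Delta| \,.
\]
We call an $E_0$-module \emph{torsion} if each element is annihilated by
a power of the maximal ideal~$\fm$.  We write $C(-,-)$ for continuous
functions.

Recall from~\cite{Mat16} that a map of commutative algebras is
\emph{descendable} if its source lies in the thick tensor ideal of
modules generated by its target.  Modules then satisfy descent along the
map.  A composite of descendable maps is descendable, and so is the first
factor of any descendable composite.

\begin{definition} \label{dfn:admissible}
  Let $B \to E$ be a map of $K(n)$-local $E_\infty$ ring spectra, and let
  $E^{[s]}$ be the $K(n)$-local smash product over~$B$ of $s+1$ copies
  of~$E$.  The map is \emph{admissible of dimension $\le d$}, where
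  $d \ge n$, if the following conditions hold.
  \begin{enumerate}
  \item It is descendable in the $K(n)$-local category.
  \item The cosimplicial ring $\pi_* E^{[\bullet]}$ is the cobar
    construction $C(\Gamma^\bullet, E_*)$ for a continuous action of a
    profinite group~$\Gamma$ on~$E_*$.
  \item $H^i(\Gamma; M) = 0$ for $i > d-n$ and each $M$ in the
    category~$\cH$ of torsion $E_0$-modules with a discrete semilinear
    $\Gamma$-action.
  \end{enumerate}
\end{definition}

\begin{example} \label{ex:galois}
  Let $U \subset \bG_n$ be an open subgroup such that $U \cap \bS_n$ has
  no element of order~$p$, and let $\Delta = U \cap \mu_{p-1}$.  Then
  $B = E_n^{hU} \to E$ is admissible of dimension $\le n^2+n$, with
  $\Gamma = U/\Delta$.

  Indeed, $L_{K(n)}S \to E_n$ is descendable by the Hopkins--Ravenel
  theorem, see~\cite[\S10]{Mat16}.  Its base change to~$B$ is a finite
  product of $B$-algebras equivalent to~$E_n$, which gives~(1).
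  Condition~(2) follows from Devinatz--Hopkins~\cite{DH04}.  The compact
  $p$-adic Lie group $(U \cap \bS_n)/\Delta$ has dimension~$n^2$ and no
  $p$-torsion, so its $p$-cohomological dimension is~$n^2$ by the
  theorems of Lazard and Serre~\cite{Ser65}.  The remaining quotient
  of~$\Gamma$ acts faithfully on~$k$, and so has no higher cohomology
  with coefficients in semilinear $\bW(k)$-modules.  This gives~(3).

  We can take $U = \bG_n$ exactly when $p-1$ does not divide~$n$.  Then
  $B = L_{K(n)}S$ and $q = 2p-2$.
\end{example}

\begin{example} \label{ex:circle}
  Let $n=1$ with $p$ odd, let $R = L_{K(1)}S$, and let $B = R^{h\bZ}$ for
  the trivial action.  The map $B \to R$ is descendable, because
  $B \simeq R \times_{R \times R} R$.  The Eilenberg--Moore theorem for
  the circle identifies $S \wedge_{S^{h\bZ}} S$, after $p$-completion,
  with a sum of $0$-spheres having mod~$p$ homology the Hopf algebra
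  $C(\bZ_p, \bF_p)$.  Hence the composite $B \to R \to E_1$ is admissible
  of dimension $\le 3$, with $\Gamma = \bZ_p^\times \times \bZ_p$.
\end{example}

Until the end of Subsection~\ref{sec:tameness} we fix an admissible map
$B \to E$ of dimension $\le d$.  Let $\cT$ be the compactly generated
category of $K(n)$-local $B$-modules, and let $\Hfin \subset \cH$ be the
subcategory of finite modules.  Each object of~$\cH$ is the union of its
finite subobjects.

\begin{lemma} \label{lem:dimension}
  Each object of~$\cH$ has injective dimension at most~$d$.  The
  injective objects are the retracts of the coinduced modules
  $C(\Gamma, J)$, with $J$ an injective torsion $E_0$-module.
\end{lemma}

\begin{proof}
  The modules $C(\Gamma,J)$ are injective by adjunction, and each object
  embeds in one of them.  For finite~$M$ they yield a spectral sequence
  \[
    H^i(\Gamma; \Ext^j_{E_0}(M,N)) \Longrightarrow \Ext_{\cH}^{i+j}(M,N) \,,
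  \]
  which vanishes for $i>d-n$ and for $j>n$.  The bound follows by Baer's
  criterion.
\end{proof}

\subsection{Connective descent data}

Let $e^{[\bullet]} = \tau_{\ge0} E^{[\bullet]}$ and $e = e^{[0]}$.  The
symmetric monoidal category $\widetilde\cQ = \Tot \Mod(e^{[\bullet]})$
contains the invertible objects $\cO(j) = \tau_{\ge qj} E^{[\bullet]}$,
and $\cO = \cO(0)$ is the unit.  The cofiber of the evident map
$\theta \colon \cO(1) \to \cO$ is the commutative algebra
$\bar\cO = \pi_0 E^{[\bullet]}$.  We write
\[
  X(j) = \cO(j) \otimes X \,, \qquad
  X\{j\} = \Sigma^{-qj} X(j) \,, \qquad
  X/\theta = \bar\cO \otimes X \,.
\]
Let $\cQ \subset \widetilde\cQ$ be the tensor ideal of objects with
torsion homotopy groups, and let $\bar\cQ$ be the category of
$\bar\cO$-modules in~$\cQ$.

On homotopy, each coface map of $e^{[\bullet]}$ is isomorphic to an
inclusion $R_* \to C(\Gamma, R_*)$.  This becomes free modulo each of the
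regular sequences $(p^i, u_1^i, \dots, u_{n-1}^i)$.  Base change of
torsion modules along a coface map is therefore $t$-exact, and is given
by $C(\Gamma,-)$ on homotopy.  As usual in flat descent, this has the
following consequences.

The categories $\cQ$ and~$\bar\cQ$ have $t$-structures with heart~$\cH$.
These are compatible with filtered colimits, and Postnikov towers
converge.  The underlying module functor~$g^*$, from~$\cQ$ to torsion
$e$-modules, is conservative and $t$-exact.  Its right adjoint~$g_*$
satisfies $\pi_* g_* N = C(\Gamma, \pi_* N)$, preserves colimits, and
obeys the projection formula
\begin{equation} \label{eq:projection}
  g_*(N) \otimes X \simeq g_*(N \otimes_e g^* X) \,.
\end{equation}
The same holds for~$\bar\cQ$, with $E_0$ in place of~$e$.  For
$M \in \cH$ and $J$ injective, the spectrum
$\map_{\bar\cQ}(M, g_* J) \simeq \map_{E_0}(M,J)$ is discrete.  Hence
$\pi_{-s} \map_{\bar\cQ}(M,N) \cong \Ext^s_{\cH}(M,N)$ for all
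$M, N \in \cH$.

The $K(n)$-local $E^{[s]}$-modules are the $\fm$-complete ones, and form
a category equivalent to that of torsion $E^{[s]}$-modules.  By descent,
we may thus identify $\cT$ with the full subcategory of~$\cQ$ on which
$\theta$ is invertible.  Descendability also implies that $Y \in \cT$ is
compact if and only if the $E$-module $g^* Y$ is compact, i.e., if and
only if each $\pi_i Y \in \cH$ is finite.  We write
$\nu Y = \tau_{\ge0} Y$.  Then $(\nu Y)[\theta^{-1}] \simeq Y$, and
$\nu Y/\theta$ has homotopy $\pi_i Y$ in degrees $0 \le i < q$ and is
zero otherwise.

\begin{lemma} \label{lem:connectivity}
  Let $X, Y \in \cQ$.  If $X/\theta$ is bounded, with homotopy in degrees
  $\le b$, and $Y$ is connective, then $\map(X,Y)$ is
  $(-b-d)$-connective.
\end{lemma}

\begin{proof}
  The Postnikov tower of~$Y$ gives a tower converging to $\map(X,Y)$,
  with layers $\Sigma^m \map_{\bar\cQ}(X/\theta, \pi_m Y)$ for $m\ge0$.
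  The $m$-th layer is $(m-b-d)$-connective by Lemma~\ref{lem:dimension}.
\end{proof}

\subsection{The localization sequence}

\begin{definition}
  Let $\cC \subset \cQ$ consist of the objects~$X$ such that
  $\pi_* g^* X$ is finitely generated over $\pi_* e = E_0[w]$.  Let
  $\cN \subset \cQ$ and $\cD \subset \bar\cQ$ consist of the bounded
  objects with homotopy in~$\Hfin$.
\end{definition}

The ring $E_0[w]$ is regular, so $X$ lies in~$\cC$ if and only if $g^*X$
is a perfect $e$-module.  In that case $X/\theta$ lies in~$\cD$, the
object $X[\theta^{-1}]$ lies in~$\cT^\omega$, and $X \to X[\theta^{-1}]$
is an isomorphism on homotopy in high degrees.

\begin{proposition} \label{prop:model}
  The objects of~$\cC$ are compact in~$\cQ$.  Inverting~$\theta$ gives an
  equivalence $\cC/\cN \simeq \cT^\omega$.  The objects $X/\theta$, for
  $X \in \cC$, generate~$\cD$ as a thick subcategory.
\end{proposition}

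\begin{proof}
  Let $X \in \cC$.  The functor $\map(X,-)$ is a totalization of functors
  corepresented by perfect modules that are uniformly bounded below.  It
  therefore preserves sums of objects that are uniformly bounded above.
  By Lemma~\ref{lem:connectivity}, each of its homotopy groups only
  depends on a fixed Postnikov truncation of the argument.  Hence it
  preserves all sums.

  For $Y \in \cC$, the fibers of the maps $Y \to Y(-j)$ lie in~$\cN$, and
  $\colim_j Y(-j) = Y[\theta^{-1}]$ is right orthogonal to~$\cN$.  By
  compactness, the mapping spectrum from $X$ to~$Y$ in $\cC/\cN$ is thus
  $\map(X, Y[\theta^{-1}])$.  So $\cC/\cN \to \cT^\omega$ is fully
  faithful.  It is essentially surjective because $\nu$ maps $\cT^\omega$
  into~$\cC$.

  Let $\omega = \pi_q E$.  For $M \in \Hfin$, the counit sits in a
  cofiber sequence
  \begin{equation} \label{eq:counit}
    M/\theta \longto M \longto \Sigma^{q+2} (\omega \otimes M)
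  \end{equation}
  in~$\cD$.  By iteration we get maps
  $M \to \Sigma^{j(q+2)} (\omega^j \otimes M)$ whose fibers lie in the
  thick subcategory in question.  These maps are null for $j(q+2) > d$,
  and then $M$ is a retract of the fiber.
\end{proof}

We henceforth view $\Ind\cC$ and $\Ind\cD$ as localizing subcategories of
$\cQ$ and~$\bar\cQ$.  They contain all the bounded objects.

The $K$-theory of a stable category with a bounded $t$-structure and a
noetherian heart equals that of the heart~\cite{Bar15},~\cite{AGH19}.  We
obtain equivalences $K(\cN) \simeq K(\Hfin) \simeq K(\cD)$ and a cofiber
sequence
\begin{equation} \label{eq:localization}
  K(\Hfin) \longto K(\cC) \longto K(\cT^\omega) \,.
\end{equation}
By d{\'e}vissage, $K(\Hfin)$ is a sum of $K$-theory spectra of finite
fields of characteristic~$p$, one for each simple object.  By Quillen's
calculation of these spectra, $K(\Hfin)/p$ is concentrated in degree
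zero.

\section{The cyclotomic trace for the connective model}
\label{sec:trace}

\subsection{Categories of finite width}

Let $\cR \subset \widetilde\cQ$ be the thick subcategory generated by
the~$\cO(j)$.  It is rigid symmetric monoidal and contains~$\bar\cO$.  By
an \emph{$\cR$-category} we mean an $\cR$-module~$\cB$ in small
idempotent complete stable categories.

Let $\bar\cB$ be the category of compact $\bar\cO$-modules in $\Ind\cB$.
It is generated by the objects $X/\theta$ with $X \in \cB$, and
$\map_{\bar\cB}(X/\theta, Y/\theta) \simeq \map_{\cB}(X, Y/\theta)$.  The
base change functor $\cB \mapsto \bar\cB$ thus preserves full embeddings,
as well as quotients.  We write $K^{\rel}(\cB)$ and $TC^{\rel}(\cB)$ for
the fibers of $K(\cB) \to K(\bar\cB)$ and $TC(\cB) \to TC(\bar\cB)$.  Both
functors take exact sequences of $\cR$-categories to cofiber sequences.
Note that $\bar\cC = \cD$, by Proposition~\ref{prop:model}.

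The rest of this subsection follows the idea of~\cite{LS25}.  We call a
class of objects \emph{periodic} if it is closed under
$X \mapsto X\{\pm1\}$.

\begin{definition}
  Let $\cW$ be an $\cR$-category that is generated, as a thick
  subcategory, by a periodic set of objects with connective mapping
  spectra.  A quotient of~$\cW$ by a thick $\cR$-subcategory has
  \emph{width $\le r$} if the mapping spectra between the images of these
  generators are $(-r)$-connective.
\end{definition}

\begin{definition}
  Let $\cB$ be an $\cR$-category, and let $r\ge1$.  An
  \emph{$r$-envelope} for~$\cB$ consists of a periodic class
  $\cJ \subset \Ind\cB$ and a class $\cG \subset \cB$ such that
  \begin{enumerate}
  \item $\map(I,J)$ is connective for all $I, J \in \cJ$,
  \item $\map(I,x)$ is $(-r)$-connective for all $I \in \cJ$ and
    $x \in \cG$,
  \item $\cJ$ lies in the closure of~$\cG$ under colimits, and
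  \item $\cB$ lies in the thick subcategory generated by~$\cJ$.
  \end{enumerate}
\end{definition}

\begin{lemma} \label{lem:step}
  If $\cB$ has an $r$-envelope, then there is an exact sequence
  $\cB \to \cW \to \cB'$ of $\cR$-categories, where $\cW$ has width
  $\le 0$ and $\cB'$ has width $\le r-1$.
\end{lemma}

\begin{proof}
  Replace $\cJ$ by a periodic subset that still satisfies~(4), and let
  $\cW$ be the thick subcategory it generates.  For $I \in \cJ$, let
  $h_I \colon \Ind\cB \to \Sp$ be the colimit-preserving functor that
  agrees with $\map(I,-)$ on~$\cB$.  By the formula for mapping spectra
  in a Verdier quotient~\cite[Thm.~I.3.3]{NS18}, there are cofiber
  sequences
  \[
    h_I(J) \longto \map_{\cW}(I,J) \longto \map_{\cW/\cB}(I,J) \,.
  \]
  For $J \in \cJ$ the first term is $(-r)$-connective by (2) and~(3), and
  the second is connective.  Hence the third is $(1-r)$-connective.
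\end{proof}

\begin{lemma} \label{lem:width}
  If $\cB$ has width $\le r$, where $r\ge1$, then $\cB$ has an
  $r$-envelope.
\end{lemma}

\begin{proof}
  Write $\cB$ as a quotient of~$\cW$, and let $\cG$ be the image of the
  given generators.  Let $\cU \subset \Ind\cB$ consist of the~$X$ such
  that $\map(x,X)$ is connective for all $x \in \cG$.  Let $\cV$ consist
  of the~$Y$ such that $\map(Y,X)$ is connective for all $X \in \cU$.  We
  set $\cJ = \cU \cap \cV$.  This class is periodic and satisfies~(1).
  It satisfies~(2) because $\Sigma^r x \in \cU$ for $x \in \cG$.

  The localization $\Ind\cW \to \Ind\cB$ has a fully faithful right
  adjoint.  It takes $X \in \cU$ to a connective module over the
  connective spectral category formed by the generators.  Such a module
  is built from the generators under colimits.  Applying the localization
  proves~(3).

  The class~$\cV$ contains $\Sigma^{-i} x$ for $x \in \cG$ and $i\ge0$,
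  and is closed under sums and extensions.  It is also closed under
  sequential colimits along maps with cofibers in~$\cV$, since the
  resulting towers of mapping spectra are surjective on~$\pi_0$.

  Given $Y \in \cV$, cone off all maps $\Sigma^{-i} x \to Y$ with
  $x \in \cG$ and $i\ge1$, and repeat this countably many times.  We
  obtain a cofiber sequence $Y \to J \to Y'$ with $J \in \cU$ and
  $Y' \in \cV$.  Then $J \in \cJ$.  If $\Sigma^s Y \in \cU$ with $s\ge1$,
  then $\Sigma^{s-1} Y' \in \cU$.  Starting from $x \in \cG$, we
  therefore reach an object of~$\cJ$ after $r$ steps.  This proves~(4).
\end{proof}

\subsection{Adams resolutions}

\begin{lemma} \label{lem:envelope}
  The $\cR$-category~$\cC$ has a $d$-envelope.
\end{lemma}

\begin{proof}
  Call $I \in \cT$ \emph{injective} if $\pi_i I$ is injective in~$\cH$
  for all~$i$, and zero unless $q$ divides~$i$.  Let
  \[
    \cJ = \{ \nu I \mid \text{$I$ injective} \} \,, \qquad
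    \cG = \{ \nu Y \mid Y \in \cT^\omega \} \,.
  \]
  The functor~$\nu$ preserves filtered colimits.  Hence~(3) holds, and in
  particular $\cJ \subset \Ind\cC$.  The class~$\cJ$ is periodic, since
  $(\nu I)\{j\} \simeq \nu(\Sigma^{-qj} I)$.  We have
  $\nu I/\theta \simeq \pi_0 I$, so (2) follows from
  Lemma~\ref{lem:connectivity}.  The tower in the proof of that lemma has
  layers $\Sigma^m \Hom_{\cH}(\pi_0 I, \pi_m I')$ in the case of
  $\map(\nu I, \nu I')$, which gives~(1).

  Let $\langle\cJ\rangle$ be the thick subcategory generated by~$\cJ$.
  For an injective torsion $E_0$-module~$J$, let $\tilde J$ be the
  $E$-module representing $\Hom_{E_0}(\pi_0(-), J)$.  Then $g_* \tilde J$
  is injective, and $\nu(g_* \tilde J)/\theta \simeq C(\Gamma,J)$.  By
  Lemma~\ref{lem:dimension}, it follows that
  $\cN \subset \langle\cJ\rangle$.

  Given $Y \in \cT$, choose embeddings $\pi_i Y \subset J_i$ into
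  injective torsion $E_0$-modules, for $0 \le i < q$.  They determine a
  map $Y \to \bigvee_i \Sigma^i g_* \tilde J_i$ that is injective on
  homotopy.  If $Y^1$ denotes its cofiber, we get a cofiber sequence
  \[
    \nu Y \longto \bigvee_{0 \le i < q} \Sigma^i \nu(g_* \tilde J_i)
    \longto \nu Y^1 \,.
  \]
  Iteration gives maps $\Sigma^{-s} \nu Y^s \to \nu Y$ with cofibers in
  $\langle\cJ\rangle$.  They are null for $s \ge q+d$, by
  Lemma~\ref{lem:connectivity} with $b = q-1$.  Hence
  $\nu Y \in \langle\cJ\rangle$.

  Finally, let $X \in \cC$.  For large~$m$ we have
  $\tau_{\ge m} X \simeq \Sigma^m \nu(\Sigma^{-m} X[\theta^{-1}])$, while
  $\tau_{<m} X \in \cN$.  This proves~(4).
\end{proof}

\begin{theorem} \label{thm:trace}
  The cyclotomic trace $K^{\rel}(\cC) \to TC^{\rel}(\cC)$ is an
  equivalence of $(q+1-d)$-connective spectra.  The spectra $THH(\cC)$
  and $THH(\cD)$ are $(-d)$-connective.
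\end{theorem}

\begin{proof}
  We use the Dundas--Goodwillie--McCarthy theorem~\cite{DGM13}, in the
  several-object form of~\cite{ES22}.  Consider a functor of connective
  spectral categories that is bijective on objects, and has
  $q$-connective fibers on mapping spectra, with $q\ge1$.  The theorem
  says that its relative $K$-theory maps by an equivalence to its
  relative topological cyclic homology.  These spectra are
  $(q+1)$-connective, by Waldhausen's connectivity estimate.

  Say that $\cB$ satisfies $(*_r)$ if $K^{\rel}(\cB) \to TC^{\rel}(\cB)$
  is an equivalence of $(q+1-r)$-connective spectra, and $THH(\cB)$ and
  $THH(\bar\cB)$ are $(-r)$-connective.  If $\cB$ has width $\le 0$, and
  $x$ and~$y$ are among the given generators, then
  $\map(x,y) \to \map(x, y/\theta)$ has the $q$-connective fiber
  $\Sigma^q \map(x, y\{1\})$.  Hence $\cB$ satisfies~$(*_0)$.

  By Lemmas~\ref{lem:step} and~\ref{lem:width} and induction on~$r$,
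  property $(*_r)$ holds for each $\cR$-category with an $r$-envelope,
  and for each one of width $\le r$.  Now apply
  Lemma~\ref{lem:envelope}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:layer}]
  Take $U = \bG_n$ in Example~\ref{ex:galois}, so that $q = 2p-2$ and
  $d = n^2+n$.  By~\eqref{eq:counit} and additivity, the composite
  $K(\cN) \to K(\cC) \to K(\cD)$ is the self-map $1-\omega$ of
  $K(\Hfin)$.  In view of~\eqref{eq:localization} and
  Theorem~\ref{thm:trace}, it remains to identify its cofiber.

  A simple object of~$\Hfin$ is annihilated by~$\fm$, and the normal
  pro-$p$ subgroup of strict automorphisms acts trivially on it.  By
  Galois descent, the simple objects are therefore the $\omega^j/\fm$,
  with $j$ taken modulo $(p^n-1)/(p-1)$, and each has endomorphism
  field~$\bF_p$.  Thus $K(\Hfin)$ is a finite sum of copies of
  $K(\bF_p)$, which $\omega$ permutes cyclically.  The cofiber of
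  $1-\omega$ is $K(\bF_p) \vee \Sigma K(\bF_p)$.
\end{proof}

\section{The algebraic $K$-theory of the chromatic tower} \label{sec:lq}

\subsection{Tameness of the connective model} \label{sec:tameness}

By the periodicity theorem~\cite{HS98} we can choose a finite pointed
complex~$A$ of type~$n+1$ whose reduced integral homology is a $p$-group.

\begin{proposition} \label{prop:tame-model}
  The functor $A \wedge \id$ is tame, both on $\Ind\cC$ and on $\Ind\cD$.
\end{proposition}

\begin{proof}
  If $M \in \cQ$ is bounded, then so is $M \otimes X$ for each
  $X \in \cC$.  Hence $M \otimes (-)$ is an endofunctor of $\Ind\cC$.  We
  call $M$ tame if this functor is tame.  By Lemma~\ref{lem:tame}, such
  objects form a thick subcategory.

  First let $M = g_* N = C(\Gamma,N)$, where $N$ is a torsion module over
  $E_0/p = k[[u_1, \dots, u_{n-1}]]$.  Let
  $P = k[u_1, \dots, u_{n-1}]$, and consider the functors
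  \begin{align*}
    \Psi &\colon \Ind\cC \longto \Mod(P) \,,
      & \Psi(X) &= E_0/p \otimes_e g^* X \,, \\
    \Psi' &\colon \Mod(P) \longto \Ind\cC \,,
      & \Psi'(Y) &= g_*(N \otimes_P Y) \,.
  \end{align*}
  Since $N$ is torsion we have $N \otimes_P E_0/p \simeq N$.  Therefore
  $\Psi'\Psi \simeq M \otimes (-)$, by~\eqref{eq:projection}.  The other
  composite takes~$P$ to $E_0/p \otimes_e C(\Gamma,N)$.  This is bounded,
  because $E_0/p = e/(w,p)$ is a perfect $e$-module.  So $\Psi\Psi'$ is
  tame by Proposition~\ref{prop:polynomial}, and $M$ is tame by
  Lemma~\ref{lem:tame}.

  Next, let $M \in \cH$ be annihilated by~$p$.  There is an exact
  sequence
  \[
    0 \longto M \longto C(\Gamma,N^0) \longto \dots
    \longto C(\Gamma,N^d) \longto M' \longto 0 \,,
  \]
  where each $N^i$ is a torsion $E_0/p$-module.  Its class in
  $\Ext_{\cH}^{d+1}(M',M)$ is zero by Lemma~\ref{lem:dimension}.  Hence
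  $M$ is a retract of the finite complex formed by the $C(\Gamma,N^i)$,
  in~$\bar\cQ$ and therefore also in~$\cQ$.  So $M$ is tame.  It follows
  that each bounded object of~$\cQ$ whose homotopy is annihilated by a
  power of~$p$ is tame.

  Finally, let $\mathbf{1} \in \cQ$ be the levelwise local cohomology
  of~$\cO$ with respect to~$\fm$.  Then $\mathbf{1} \otimes X \simeq X$
  for $X \in \cQ$, so that
  $A \wedge \id \simeq (A \wedge \mathbf{1}) \otimes (-)$.  Since
  $A \wedge E \simeq *$, the spectrum
  $A \wedge e \simeq \Sigma^{-1} A \wedge \tau_{<0} E$ is bounded.  Local
  cohomology has finite amplitude, so $A \wedge \mathbf{1}$ is also
  bounded.  It is annihilated by a power of~$p$, and is therefore tame.

  For $\Ind\cD$ the same proof applies, with $\bar\cQ$, $\bar\cO$
  and~$E_0$ in place of $\cQ$, $\cO$ and~$e$.  In this case it is clear
  that $A \wedge E_0$ is bounded.
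\end{proof}

\begin{theorem} \label{thm:admissible}
  For each admissible map $B \to E$, the $K$-theory of compact
  $K(n)$-local $B$-modules is virtually bounded above.
\end{theorem}

\begin{proof}
  The spectra $THH(\cC)$ and $THH(\cD)$ are bounded below by
  Theorem~\ref{thm:trace}.  Hence $TC(\cC)$ and $TC(\cD)$ are virtually
  bounded above, by Proposition~\ref{prop:tame-model} and
  Corollary~\ref{cor:tame-tc}.  The same then holds for
  $K^{\rel}(\cC) \simeq TC^{\rel}(\cC)$.  It also holds for
  $K(\cD) \simeq K(\Hfin)$, whose mod~$p$ reduction is discrete.
  Therefore it holds for $K(\cC)$, and for $K(\cT^\omega)$
  by~\eqref{eq:localization}.
\end{proof}

\subsection{Lowering the type}

\begin{lemma} \label{lem:type}
  Let $X$ be a $K(L_nS)$-module that is virtually bounded above.  Then
  $X$ has the Lichtenbaum--Quillen property of height~$n+1$.
\end{lemma}

\begin{proof}
  Clausen--Mathew--Naumann--Noel~\cite[Thm.~C]{CMNN24} prove that
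  $K(L_n^f S)$ is $T(m)$-acyclic for each $m \ge n+2$.  Hence so is~$X$.
  The fiber~$N$ of $X_{(p)} \to L_{n+1}^f X$ is therefore $T(m)$-acyclic
  for every $m\ge0$.  By the thick subcategory theorem~\cite{HS98},
  $V \wedge N \simeq V \wedge X$ is bounded above for all finite~$V$ of
  sufficiently large type.

  Let $V$ have type $m\ge0$, with a $v_m$ self-map~$v$, where $v=p$ if
  $m=0$.  Suppose that $V/v \wedge N$ is bounded above.  Then $v$ acts
  injectively on $\pi_*(V \wedge N)$ in high degrees.  It does not lower
  degrees, and each class is annihilated by one of its powers.  Hence
  $V \wedge N$ is bounded above.  By descending induction on~$m$ we reach
  the case $V = S_{(p)}$.
\end{proof}

\subsection{Proof of the main theorem} \label{sec:finale}

All the spectra in Theorem~\ref{thm:main} are $K(L_nS)$-modules.  By
Lemma~\ref{lem:type}, it suffices to show that they are virtually bounded
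above.  For (2) and~(3) this is Theorem~\ref{thm:admissible}, applied to
Example~\ref{ex:galois}.

On $E(m)$-local spectra, $L_{m-1}$ is the finite localization away from
a type~$m$ complex~\cite[\S6]{HSt99}.  For each $E_\infty$ ring
spectrum~$R$ and each $m\ge1$, we thus have a cofiber sequence
\begin{equation} \label{eq:tower}
  K(\cT_m(R)^\omega) \longto K(L_m R) \longto K(L_{m-1} R) \,,
\end{equation}
where $\cT_m(R)$ is the category of $K(m)$-local $L_{K(m)}R$-modules.
The Voevodsky--Rost theorem~\cite{Voe11} implies that $V \wedge K(\bQ)$
and $V \wedge K(\bQ_p)$ are bounded above for $V$ of type~$2$.

For~(1), take $R = S$.  Since $p>n+1$, no integer $1 \le m \le n$ is
divisible by $p-1$.  The claim follows from~(2) and~\eqref{eq:tower} by
induction on~$m$, starting from $K(\bQ)$.

For~(4), take $R = L_{K(2)}S$ with $p\ge5$.  The layer for $m=2$ is
covered by~(2).  By~\cite[\S8]{DH04} we have
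$R \simeq (E_2^{h\bG_2^1})^{h\bZ}$, where $\bG_2^1$ is the kernel of the
reduced determinant $\bG_2 \to \bZ_p$.  This gives an $E_\infty$ map
$S^{h\bZ} \to R$, whose restriction to the cell in dimension~$-1$ is the
class $\zeta \in \pi_{-1} R$.  The chromatic splitting theorem at height
two, which follows from the calculations of Shimomura--Yabe
(see~\cite{Beh12}), says that $(1,\zeta) \colon S^0 \vee S^{-1} \to R$ is
a $K(1)$-equivalence, and that $\pi_* L_0 R$ is an exterior algebra
over~$\bQ_p$ on classes in degrees $-1$ and~$-3$.

Thus $L_{K(1)} R \simeq (L_{K(1)}S)^{h\bZ}$, and the layer for $m=1$ is
covered by Theorem~\ref{thm:admissible} and Example~\ref{ex:circle}.
Finally, Burklund--Levy~\cite{BL23} show that a coconnective ring
spectrum whose $\pi_0$ is a field has the same connective $K$-theory as
that field.  Hence $K(L_0 R)$ agrees with $K(\bQ_p)$ in non-negative
degrees, and is virtually bounded above.  By~\eqref{eq:tower}, so is
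$K(L_2 R) = K(R)$.  \qed

\end{document}
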